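\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\Q{{\mathbb Q}}
\def\eps{{\varepsilon}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Harnack and log-Sobolev inequalities for the Burgers equation]
{Harnack and logarithmic Sobolev inequalities for the stochastic Burgers
equation driven by white noise}
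\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Burgers equation on $(0,1)$ with Dirichlet boundary conditions
and noise $(-\Delta)^\gamma dW_t$. For $\gamma\in[0,1/4)$ we prove that its
Markov semigroup satisfies the Harnack inequality
\[
P_t\varphi(x)\le e^{C/t^3}P_t\varphi(y),\qquad
x,y\in L^2(0,1),\quad \varphi\ge0,\quad 0<t\le1,
\]
where $C$ does not depend on $x$ or $y$. The exponent $3$ is optimal. Hence the
transition densities with respect to the invariant measure are bounded above and
away from zero. We then prove that the invariant measure satisfies a logarithmic
Sobolev inequality, with no smallness assumption. Finally, we establish the
Harnack inequality, with $t^5$ in place of $t^3$, in the singular regime
$\gamma\in(1/4,1/2]$. This covers the open KPZ equation with arbitrary boundary
parameters.
\end{abstract}

\maketitle

\noindent{\small{\it Keywords:} Stochastic Burgers equation; open KPZ equation;
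Harnack inequality; logarithmic Sobolev inequality; Bou\'e--Dupuis formula.}

\section{Introduction}

Let $\Lambda=(0,1)$ and let $W$ be a cylindrical Wiener process on
$H=L^2(\Lambda)$. This paper is about the law of the solution $X^x$ of
\begin{equation}\label{eq:B}
\begin{cases}
\mathrm dX_t=\big(\Delta X_t+\frac12\partial_\xi(X_t^2)\big)\dd t
+(-\Delta)^\gamma\dd W_t,\\
X_0=x,\qquad X_t|_{\partial\Lambda}=0,
\end{cases}
\end{equation}
and about its Markov semigroup $P_t\varphi(x)=\E\varphi(X_t^x)$. The case
$\gamma=0$ is that of space-time white noise \cite{DPDT}. For $\gamma<1/4$ the
solution is a function. For $\gamma\in[1/4,1/2]$ it is a distribution, defined
through the Cole--Hopf transform, and for $\gamma=1/2$ it is the derivative of
the solution of the open KPZ equation \cite{CSh}.

For $\gamma\in[0,1/4)$, De Vecchi, Jan\'ak and Priola \cite{DJP} recently used
the Bou\'e--Dupuis formula to show that, for some $\lambda>0$,
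\begin{equation}\label{eq:DJP}
\log\E\exp\Big(\lambda\sup_{t\le1}\|X_t^x\|_{L^2}^2\Big)\le C(1+\|x\|_{L^2}^2);
\end{equation}
see also \cite{BFZ}. They deduced Gaussian tails for the invariant measure $\mu$
and a local Lipschitz estimate for $P_t\varphi$, and they pointed to log-Harnack
inequalities and Hamilton--Jacobi--Bellman equations as further uses. For
dissipative equations, statements of this kind follow from two structural
inequalities: a Harnack inequality for $P_t$ and a logarithmic Sobolev inequality
for $\mu$. Our aim is to prove both for \eqref{eq:B}.

Our first result (Theorem \ref{thm:H}) is that, for $\gamma\in[0,1/4)$ and
$0<t\le1$,
\begin{equation}\label{eq:Hintro}
P_t\varphi(x)\le
\exp\Big(C\min\big\{t^{-3},\,t^{-5/2}\|x-y\|_{L^1}\big\}\Big)P_t\varphi(y)
\end{equation}
for all $x,y\in H$ and all Borel $\varphi\ge0$. The rate $t^{-3}$ cannot be
improved (Proposition \ref{prop:sharp}). It follows that
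\begin{equation}\label{eq:kernelintro}
e^{-C/t^3}\mu\le P_t(x,\cdot)\le e^{C/t^3}\mu,\qquad x\in H,
\end{equation}
and that the transition densities converge to $1$ uniformly and exponentially
fast (Theorem \ref{thm:kernel}).

Our second result (Theorem \ref{thm:LSI}) is the logarithmic Sobolev inequality
\begin{equation}\label{eq:LSIintro}
\int_Hg^2\log\frac{g^2}{\int g^2\dd\mu}\dd\mu\le C\int_H\|Dg\|_{L^2}^2\dd\mu,
\end{equation}
again for every $\gamma\in[0,1/4)$. It gives a Poincar\'e inequality and Gaussian
concentration for all Lipschitz functions on $H$. The Gaussian tail of the norm
under $\mu$ is a special case.

Our third result (Theorem \ref{thm:sing}) concerns the singular regime, which
\cite{DJP} leaves for future work. For $\gamma\in(1/4,1/2]$ we prove
\eqref{eq:kernelintro} with $t^5$ in place of $t^3$. In particular, for the open
KPZ equation started from any continuous profile, the law of the height
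increments at a positive time is bounded above and below by multiples of the
stationary measure.

None of the proofs is perturbative: changing the viscosity or the intensity of
the noise only changes the constants. We do not prove the Harnack inequality at
the borderline value $\gamma=1/4$, nor \eqref{eq:LSIintro} in the singular
regime, and we do not claim that the exponent $5$ is optimal.

Let us compare these results with earlier work. In infinite dimensions one
normally uses Wang's Harnack inequality \cite{Wang},
$(P_t\varphi(x))^p\le C(p,t,x,y)P_t(\varphi^p)(y)$ with $p>1$, or the weaker
log-Harnack inequality. Wang's inequality is known for equations with dissipative
drift, where a superlinear damping also gives ultraboundedness \cite{DRW}. For
the Burgers equation, a log-Harnack inequality was proved in \cite{WWX} for a
class of trace class noises. Inequality \eqref{eq:Hintro} has $p=1$. It is false
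for the stochastic heat equation, because the ratio of two different translates
of a Gaussian measure is unbounded. It is therefore an effect of the transport
term, although this term conserves energy.

Exponential convergence in total variation is known for the Burgers equation
\cite{GM} and for the open KPZ equation \cite{Parekh}. Estimates which are
uniform in the initial condition go back to Sinai \cite{Sinai}; see also
\cite{Bor,Rosati,GK}. Such results compare the probabilities of typical events,
whereas \eqref{eq:kernelintro} applies to events of arbitrarily small
probability. An upper bound in this spirit is known for the Airy line ensemble
\cite{Dau}, by means of its Gibbs property. Logarithmic Sobolev inequalities for
invariant measures of SPDEs are known for dissipative drifts \cite{DDG} and for
some explicit Gibbs measures, see e.g.\ \cite{BaD}. The drift in \eqref{eq:B} is
neither dissipative nor a gradient, and no formula for $\mu$ is available when
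$\gamma<1/4$. To our knowledge, even the Poincar\'e inequality for $\mu$ is new.

We now describe the method. As in \cite{DJP}, we start from the Bou\'e--Dupuis
formula, which writes $\psi_t=\log P_te^\psi$ as the value of a control problem.
The key point is that a solution driven by a control of energy $E$ can be reached
from any other initial condition by a correction whose energy is only of order
$\sqrt E$. This uses an Oleinik-type bound for rough forcing and a coupling by
change of measure in the spirit of \cite{ATW}. Consequently the oscillation of
$\psi_t$ is bounded by a \emph{sublinear} function of the oscillation of $\psi$.
Iterating over dyadic times removes the dependence on $\psi$ altogether, which
gives \eqref{eq:kernelintro}.

For \eqref{eq:LSIintro} we use the F\"ollmer drift \cite{Fol} and the
Clark--Ocone formula, as in \cite{CHL}. The usual argument needs a bounded
linearized flow, and here the flow is unbounded. Instead we bound the drift by
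the height of the solution, and the height by the drift. The exponents in these
two bounds and in \eqref{eq:Hintro} match exactly, and the estimate closes.

Section \ref{sec:prel} contains notation and estimates for the linearized
equation. The Harnack inequality is proved in Section \ref{sec:H}. Section
\ref{sec:appl} deals with the invariant measure and the logarithmic Sobolev
inequality. Section \ref{sec:sing} treats the singular regime, using facts on the
multiplicative heat equation which are proved in Appendix \ref{app}.

\section{Notation and preliminary results}\label{sec:prel}

\subsection{Notation}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar
product of $H$, $\|\cdot\|_p$ for the norm of $L^p(\Lambda)$, and
$\partial=\partial_\xi$. The space of continuous functions on $[0,1]$ vanishing
at both ends is $C_0$. The Dirichlet and Neumann Laplacians are $A$ and $A_N$.
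Their eigenfunctions are $e_k=\sqrt2\sin(k\pi\xi)$, respectively $c_0=1$ and
$c_k=\sqrt2\cos(k\pi\xi)$, $k\ge1$. We set $G=(-A)^\gamma$ and
$\osc\psi=\sup\psi-\inf\psi$. For a probability measure $\nu$ we write
$\nu(f)=\int f\dd\nu$ and $\Ent_\nu f=\nu(f\log f)-\nu(f)\log\nu(f)$. The space
$C_b^1(H)$ consists of the bounded functions with bounded and continuous
Fr\'echet derivative. The filtration is the augmented filtration of $W$, and
$\E_s$ is the conditional expectation at time $s$.

Until the end of Section \ref{sec:appl} we fix $\gamma\in[0,1/4)$ and
$\eps\in(0,1/2-2\gamma)$. The constants $c,C>0$ depend only on these numbers and
may change from line to line. We recall that
\begin{equation}\label{eq:heat}
e^{rA}\partial=\partial e^{rA_N},\qquad
\|\partial e^{rA_N}f\|_p\le Cr^{-1/2}\|f\|_p,\qquad r>0,\ 1\le p\le\infty.
\end{equation}
Since $H^{1-2\gamma}\subset C^\eps$, for $u\in H$ we have
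\begin{equation}\label{eq:G}
\|e^{rA}Gu\|_{C^\eps}\le Cr^{-1/2}\|u\|,\qquad
Gu=\partial\phi\ \text{ with }\ \|\phi\|_{C^\eps}\le C\|u\|,
\end{equation}
where $\phi=-\sum_{k\ge1}(k\pi)^{2\gamma-1}\langle u,e_k\rangle c_k$. Finally, let
\[
z(t)=\int_0^te^{(t-s)A}G\dd W_s,\qquad N=\sup_{t\le1}\|z(t)\|_{C^\eps}.
\]
By the Kolmogorov test, $z\in C([0,1];C_0)$ a.s.\ and $N$ has moments of all
orders (the increments of $z$ are estimated in \cite[Appendix C]{DJP}).

\subsection{The controlled equation and the Bou\'e--Dupuis formula}

Let $\tau\in(0,1]$. For $x\in H$ and $\zeta\in C([0,\tau];C_0)$, the equation
\[
X_t=e^{tA}x+\frac12\int_0^te^{(t-s)A}\partial(X_s^2)\dd s+\zeta(t)
\]
has a unique solution $X=\Psi(x,\zeta)$ in the space of paths in
$C([0,\tau];H)\cap C((0,\tau];C_0)$ with finite norm
$\sup_t(\|X_t\|+t^{1/4}\|X_t\|_\infty)$. This is the usual fixed point argument,
followed by the energy estimate for $X-\zeta$ (see \cite{DPDT} and
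\cite[Appendix B]{DJP}). By the implicit function theorem, $\Psi$ is of class
$C^1$. The solution of \eqref{eq:B} is $X^x=\Psi(x,z)$.

For $u\in L^2(0,\tau;H)$ we put
\[
|u|^2=\int_0^\tau\|u_s\|^2\dd s,\qquad z_u(t)=\int_0^te^{(t-s)A}Gu_s\dd s,\qquad
X^{x,u}=\Psi(x,z+z_u).
\]
The map $u\mapsto z_u$ is bounded into $C([0,\tau];H^{1-2\gamma})$, hence into
$C([0,\tau];C_0)$. A \emph{control} is a predictable $H$-valued process with
$\E|u|^2<\infty$.

The Bou\'e--Dupuis formula (\cite{BD}, and \cite[Theorem 3.6]{BuD} in infinite
dimensions) states that, for a bounded Borel functional $F$ of $W$,
$\log\E e^{F(W)}$ is the supremum over all controls of
$\E[F(W+\int_0^\cdot u_s\dd s)-\frac12|u|^2]$. Thus, for bounded Borel
$\psi:H\to\R$,
\begin{equation}\label{eq:BD}
\psi_\tau(x):=\log P_\tau e^\psi(x)
=\sup_u\E\Big[\psi(X^{x,u}_\tau)-\frac12|u|^2\Big].
\end{equation}
Since $\psi_\tau\ge\inf\psi$, the supremum may be restricted to controls with
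$\E|u|^2\le2\osc\psi$.

\subsection{The linearized equation}

Let $b\in C((0,\tau];C_0)$ satisfy $\sup_tt^{1/4}\|b_t\|_\infty<\infty$, and let
$J_{s,t}$ be the evolution operator on $H$ of
\begin{equation}\label{eq:lin}
\partial_tw=Aw+\partial(bw).
\end{equation}
With $b=X^{x,u}$, the derivative of $u\mapsto X_t^{x,u}$ in the direction $v$ is
$\int_0^tJ_{s,t}Gv_s\dd s$.

\begin{lemma}\label{lem:J}
Let $0\le s<t\le\tau$ and
$\kappa=(t-s)^{-1/2}+\sup\{\|b_r\|_\infty:\frac{s+t}2\le r\le t\}$.
\begin{enumerate}
\item[(i)] $\|J_{s,t}w\|_1\le\|w\|_1$ for $w\in H$.
\item[(ii)] If $\partial g\in H$, then $J_{s,t}\partial g=\partial\tilde g$ with
$\|\tilde g\|_\infty\le\|g\|_\infty$.
\item[(iii)] $J_{s,t}G$ extends to a bounded operator on $H$, of norm at most
$C\kappa^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For smooth $b$, (i) is the usual $L^1$ contraction. Assertion (ii) is the maximum
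principle for $\partial_tg=A_Ng+b\,\partial g$, since $\partial g$ solves
\eqref{eq:lin}. The general case follows by approximating $b$ in
$L^3(0,\tau;C_0)$.

To prove (iii) we first show that
\begin{equation}\label{eq:Jinf}
\|J_{s,t}\partial g\|_\infty\le C\kappa\|g\|_\infty.
\end{equation}
Let $t'=t-\delta\kappa^{-2}$ with $\delta\le1/2$, so that $t'\ge(s+t)/2$. Put
$w_r=J_{s,r}\partial g$ and $m=\sup_{t'<r\le t}(r-t')^{1/2}\|w_r\|_\infty$. Write
\eqref{eq:lin} in mild form from time $t'$. By (ii) and \eqref{eq:heat},
\[
m\le C\|g\|_\infty+C\kappa(t-t')^{1/2}m=C\|g\|_\infty+C\delta^{1/2}m.
\]
Taking $\delta$ small gives \eqref{eq:Jinf}.

By (i), \eqref{eq:heat} and \eqref{eq:Jinf}, the operator
$J_{s,t}\partial e^{rA_N}$ has norm at most $Cr^{-1/2}$ on $L^1$ and at most
$C\kappa$ on $L^\infty$. By the Riesz--Thorin theorem its norm on $H$ is at most
$C\kappa^{1/2}r^{-1/4}$. Now $(-A)^{1/2}e^{rA}$ is $\partial e^{rA_N}$ composed
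with the isometry $e_k\mapsto-c_k$. Splitting $e^{rA}=e^{rA/2}e^{rA/2}$, we get
\[
\|J_{s,t}(-A)^{1/2}e^{rA}\|_{H\to H}\le C\kappa^{1/2}r^{-1/4}e^{-r}.
\]
It remains to use
$G=\Gamma(\frac12-\gamma)^{-1}\int_0^\infty r^{-1/2-\gamma}(-A)^{1/2}e^{rA}\dd r$
and $\gamma<1/4$.
\end{proof}

\section{Bou\'e--Dupuis formula and the Harnack inequality}\label{sec:H}

\subsection{An a-priori estimate independent of the initial condition}

The next estimate is deterministic. It says that the height of the solution is
of the order of the square root of the forcing. It replaces Oleinik's inequality,
which requires a differentiable forcing. The proof adapts the classical argument
for the semiconcavity of value functions \cite{CS}.

\begin{proposition}\label{prop:apriori}
Let $\tau\in(0,1]$, $q\in\{4,\infty\}$, $x\in H$ and $u\in L^{q/2}(0,\tau;H)$. Let
$\zeta\in C([0,\tau];C_0)$ satisfy $\sup_t\|\zeta(t)\|_{C^\eps}\le K$. Set
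$X=\Psi(x,\zeta+z_u)$ and $S(t)=\|X_t\|_\infty$. Then
\[
\|tS(t)\|_{L^q(0,\tau)}\le
C\Big(\tau^{1/q}(1+\tau K)+\tau\|u\|_{L^{q/2}(0,\tau;H)}^{1/2}\Big).
\]
\end{proposition}

\begin{proof}
Extend $x,\zeta,u,X$ to odd $2$-periodic functions of $\xi\in\R$. Taking Fej\'er
means in space and mollifying in time, and using the continuity of $\Psi$, we may
assume that $x,\zeta,u$ are smooth. Then so is $X$. Write $Gu_t=\partial\phi_t$ as
in \eqref{eq:G}. The odd function $X-\zeta$ has a periodic primitive $h$. After
adding a function of time,
\[
\partial_th=\partial^2h+\tfrac12X^2+\phi,\qquad \partial h=X-\zeta.
\]

\emph{Step 1: second differences of $h$.} Fix $0<r\le t\le\tau$ and $\xi\in\R$.
Let $B$ be an auxiliary real Brownian motion, $a$ a bounded adapted process, and
$\xi_s=\xi+\int_0^sa_{s'}\dd s'+\sqrt2B_s$. It\^o's formula for $h(t-s,\xi_s)$
gives
\begin{equation}\label{eq:verif}
h(t,\xi)=\mathbf E\Big[h(t-r,\xi_r)+\int_0^r
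\Big(-\tfrac12a_s^2+a_s\zeta+\phi+\tfrac12(X-a_s)^2\Big)\dd s\Big],
\end{equation}
where $\zeta,\phi,X$ are evaluated at $(t-s,\xi_s)$. Choose the feedback
$a_s=X(t-s,\xi_s)$. Then the last term vanishes and $|a_s|\le S(t-s)$.

For $\ell>0$, apply \eqref{eq:verif} also to the paths $\xi_s\pm\ell(1-s/r)$.
They start from $\xi\pm\ell$, have drifts $a_s\mp\ell/r$, and end at $\xi_r$.
Dropping the nonnegative last term for these two paths, we obtain
\begin{multline*}
h(t,\xi+\ell)+h(t,\xi-\ell)-2h(t,\xi)\\
\ge-\frac{\ell^2}r-CK\ell^{1+\eps}
-C\ell^\eps\int_{t-r}^t\big(KS(s)+\|u_s\|\big)\dd s.
\end{multline*}
Define
\[
\beta=\frac2t+K+\sup_{0<r\le t/2}
\Big(\frac1r\int_{t-r}^t\big(KS(s)+\|u_s\|\big)\dd s\Big)^{1/2}.
\]
For $\ell\le1$ we take $r=\ell^{1-\eps/2}/\beta\le t/2$ and find
\begin{equation}\label{eq:semi}
h(t,\xi+\ell)+h(t,\xi-\ell)-2h(t,\xi)\ge-C\beta\ell^{1+\eps/2}.
\end{equation}

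\emph{Step 2: conclusion.} Let $D_\ell=(h(t,\xi+\ell)-h(t,\xi))/\ell$. By
\eqref{eq:semi} at the point $\xi+\ell$, we have
$D_\ell\le D_{2\ell}+C\beta\ell^{\eps/2}$ for $\ell\le1$. By periodicity $D_2=0$.
Summing over $\ell=2^{-j}$, $j\ge0$, gives $\partial h(t,\xi)\le C\beta$. As
$\partial h$ is odd, $\|\partial h(t)\|_\infty\le C\beta$, and hence
$S(t)\le C\beta$.

Let $\cM$ be the Hardy--Littlewood maximal operator on $(0,\tau)$ and put
$F(t)=tS(t)$. For every $\delta\in(0,1)$ the bound $S(t)\le C\beta$ and Young's
inequality give
\[
F(t)\le C_\delta(1+\tau K)+C\tau\big(\cM\|u\|\big)(t)^{1/2}+\delta\,\cM F(t).
\]
The operator $\cM$ is bounded on $L^q$ and on $L^{q/2}$, and $F$ is bounded. We
take $L^q$ norms and choose $\delta$ small.
\end{proof}

\subsection{Coupling of controlled solutions}

What matters in the next lemma is that $|v|^2$ grows only linearly in $|u|$.

\begin{lemma}\label{lem:coupling}
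Let $\tau\in(0,1]$, $x,y\in H$, and let $u$ be a control. There is a control $v$
such that, a.s., $X_\tau^{y,u+v}=X_\tau^{x,u}$ and
\begin{align}
|v|^2&\le C\big(\tau^{-3}(1+N^2)+\tau^{-3/2}|u|\big),\label{eq:cost1}\\
|v|^2&\le C\|x-y\|_1^2\big(\tau^{-2}(1+N)+\tau^{-5/4}|u|^{1/2}\big).\label{eq:cost2}
\end{align}
\end{lemma}

\begin{proof}
Let $X=X^{x,u}$ and $S(t)=\|X_t\|_\infty$. Put $a(t)=1$ on $[0,\tau/2]$ and
$a(t)=(2-2t/\tau)^2$ on $[\tau/2,\tau]$. Let $w$ solve, path by path,
\[
\partial_tw=Aw+\partial\big((X+\tfrac12aw)w\big),\qquad w_0=y-x.
\]
This equation is locally well posed in the same space as the Burgers equation.
Since $\int w^2\partial w=0$,
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}\|w\|^2\le-\|\partial w\|^2+S^2\|w\|^2.
\end{equation}
As $S^2$ is integrable, $w$ exists on $[0,\tau]$. It is adapted, and $\|w_t\|_1$
is nonincreasing by Lemma \ref{lem:J}(i). Set
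\[
Y=X+aw,\qquad v=a'G^{-1}w.
\]
Then $Y=X^{y,u+v}$ and $Y_\tau=X_\tau$. The operator $G^{-1}$ is bounded and
$(a')^2=16a/\tau^2$ on $(\tau/2,\tau)$. Therefore
\begin{equation}\label{eq:v}
|v|^2\le\frac C{\tau^2}\int_{\tau/2}^\tau a(t)\|w_t\|^2\dd t<\infty.
\end{equation}
Write $[X]=(\tau^{-1}\int_{\tau/4}^\tau\|X_t\|_\infty^4\dd t)^{1/4}$. Proposition
\ref{prop:apriori} with $q=4$ gives
\begin{equation}\label{eq:XY}
[X]\le C\big(\tau^{-1}+N+\tau^{-1/4}|u|^{1/2}\big),\qquad
[Y]\le C\big(\tau^{-1}+N+\tau^{-1/4}|u+v|^{1/2}\big).
\end{equation}

On $[\tau/4,\tau/2]$ we have $w=Y-X$. Hence $\|w_t\|_1\le C([X]+[Y])$ for
$t\ge\tau/2$. Also $a\|w\|^2\le\|w\|_1\|Y-X\|_\infty$. Inserting these bounds in
\eqref{eq:v},
\[
|v|^2\le\frac C\tau\big([X]+[Y]\big)^2
\le C\Big(\tau^{-3}(1+N^2)+\tau^{-3/2}\big(|u|+|v|\big)\Big).
\]
Absorbing the last term gives \eqref{eq:cost1}. In particular $v$ is a control.

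For \eqref{eq:cost2}, let $m=\|x-y\|_1>0$ and $\theta=\|w\|^2/m^2$. From
$\|w\|^2\le m\|w\|_\infty$ and $\|w\|_\infty^2\le\|w\|\,\|\partial w\|$ we get
Nash's inequality $\|w\|^3\le m^2\|\partial w\|$. So \eqref{eq:energy} yields
$\theta'\le-\theta^3+S^2\theta$. With $\chi=t-\tau/4$, Young's inequality gives
\[
(\chi^{3/2}\theta)'\le-\tfrac12\chi^{3/2}\theta^3+C+C\chi^{3/2}S^3
\qquad\text{on }(\tau/4,\tau).
\]
Integrating, $(\tau^{-1}\int_{\tau/2}^\tau\theta^3)^{1/3}\le C(\tau^{-1/2}+[X])$.
By \eqref{eq:v}, $|v|^2\le Cm^2\tau^{-1}(\tau^{-1/2}+[X])$, and \eqref{eq:cost2}
follows from \eqref{eq:XY}.
\end{proof}

\subsection{The Harnack inequality}

\begin{theorem}\label{thm:H}
Let $\gamma\in[0,1/4)$. There is $C>0$ such that, for all $t\in(0,1]$, all
$x,y\in H$ and all Borel $\varphi:H\to[0,\infty]$,
\begin{align}
P_t\varphi(x)&\le\exp\big(Ct^{-3}\big)\,P_t\varphi(y),\label{eq:H1}\\
P_t\varphi(x)&\le\exp\big(Ct^{-5/2}\|x-y\|_1\big)\,P_t\varphi(y).\label{eq:H2}
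\end{align}
\end{theorem}

\begin{proof}
Approximating $\varphi$ by $(\varphi\wedge n)+1/n$, we may assume that
$\varphi=e^\psi$ with $\psi$ bounded. Put $\cO=\osc\psi$ and let $\tau\in(0,1]$.
Given a control $u$, take $v$ from Lemma \ref{lem:coupling} and use $u+v$ as a
competitor in \eqref{eq:BD} at the point $y$. The terminal values are the same,
so
\begin{equation}\label{eq:diff}
\psi_\tau(x)-\psi_\tau(y)\le\sup_{\E|u|^2\le2\cO}
\Big((2\cO)^{1/2}\big(\E|v|^2\big)^{1/2}+\tfrac12\E|v|^2\Big).
\end{equation}
For these controls, \eqref{eq:cost1} gives
$\E|v|^2\le C(\tau^{-3}+\tau^{-3/2}\cO^{1/2})$. By Young's inequality,
\[
\osc\psi_\tau\le C\big(\tau^{-3}+\tau^{-3/4}\cO^{3/4}\big)
\le\tfrac1{16}\osc\psi+C\tau^{-3}.
\]
This holds for every bounded Borel $\psi$. Since $\psi_t=(\psi_{t/2})_{t/2}$, we
obtain $\osc\psi_t\le\frac1{16}\osc\psi_{t/2}+Ct^{-3}$. After $n$ iterations,
using $\osc\psi_s\le\osc\psi$,
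\[
\osc\psi_t\le16^{-n}\osc\psi+Ct^{-3}\sum_{j<n}(8/16)^j.
\]
Letting $n\to\infty$ gives $\osc\psi_t\le Ct^{-3}$, which is \eqref{eq:H1}.

Next apply \eqref{eq:diff} with $\tau=t/2$ and with $\psi_{t/2}$ in place of
$\psi$. Now $\cO\le Ct^{-3}$, so \eqref{eq:cost2} gives
$\E|v|^2\le Ct^{-2}\|x-y\|_1^2$. Hence
\[
\psi_t(x)-\psi_t(y)\le Ct^{-5/2}\|x-y\|_1+Ct^{-2}\|x-y\|_1^2.
\]
Dividing the segment from $x$ to $y$ into $n$ equal parts and letting
$n\to\infty$ removes the quadratic term. This proves \eqref{eq:H2}.
\end{proof}

\begin{proposition}\label{prop:sharp}
There is $c>0$ such that for every small $t>0$ one can find $x\in H$ and
$\varphi>0$ with $P_t\varphi(0)<\infty$ and
$P_t\varphi(x)\ge e^{c/t^3}P_t\varphi(0)$.
\end{proposition}

\begin{proof}
Let $l(x)=\langle x,e_1\rangle$. By Lemma \ref{lem:J}(ii), \eqref{eq:G} and an
integration by parts, $|l(J_{s,t}Gv)|\le C\|v\|$ for $v\in H$. Thus $l(X_t^0)$ is
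a $C\sqrt t$-Lipschitz function of $W$ along Cameron--Martin directions. By
Gaussian concentration,
\[
\log P_te^{\lambda l}(0)\le\lambda\,\E\,l(X_t^0)+C_1\lambda^2t,\qquad\lambda>0.
\]
Testing \eqref{eq:B} against $e_1$ and using
$\E\|X_s^x\|^2\le C(1+\|x\|^2)$, which follows from \eqref{eq:DJP}, we get
$|\E\,l(X_t^x)-l(x)|\le C_2t(1+\|x\|^2)$. Take $x=ae_1$ with $a=1/(4C_2t)$. For
small $t$ we then have $\E\,l(X^x_t)-\E\,l(X_t^0)\ge a/2$. By Jensen's
inequality,
\[
\log P_te^{\lambda l}(x)-\log P_te^{\lambda l}(0)\ge\lambda a/2-C_1\lambda^2t.
\]
For $\lambda=a/(4C_1t)$ the right-hand side equals $a^2/(16C_1t)=c/t^3$.
\end{proof}

\section{Applications to the invariant measure}\label{sec:appl}

\subsection{Two-sided bounds for the transition probabilities}

\begin{theorem}\label{thm:kernel}
Let $\gamma\in[0,1/4)$ and let $\mu$ be the unique invariant measure of $(P_t)$.
For all $x\in H$ and all Borel sets $B\subset H$,
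\begin{align*}
e^{-C/t^3}\mu(B)\le P_t(x,B)&\le e^{C/t^3}\mu(B),&&0<t\le1,\\
|P_t(x,B)-\mu(B)|&\le Ce^{-ct}\mu(B),&&t\ge1.
\end{align*}
In particular $P_t$ maps $L^1(\mu)$ into the bounded functions for every $t>0$.
\end{theorem}

\begin{proof}
By \eqref{eq:H1}, $P_1(x,\cdot)\ge e^{-C}P_1(0,\cdot)$ for all $x$. This is
Doeblin's condition. It gives existence and uniqueness of $\mu$, and
$\osc P_t\varphi\le Ce^{-ct}\osc\varphi$. The first assertion follows by
integrating \eqref{eq:H1} against $\mu$ in either variable. For the second,
\[
|P_t(x,B)-\mu(B)|\le\osc P_{t-1}(P_11_B)\le Ce^{-ct}\sup P_11_B
\le Ce^{-ct}\mu(B).\qedhere
\]
\end{proof}

\subsection{The logarithmic Sobolev inequality}

\begin{theorem}\label{thm:LSI}
Let $\gamma\in[0,1/4)$. There is a constant $C_{LS}$ such that
\begin{equation}\label{eq:LSI}
\Ent_\mu(g^2)\le C_{LS}\int_H\|Dg\|^2\dd\mu,\qquad g\in C_b^1(H).
\end{equation}
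For every $t_0>0$ the same inequality holds for the measures $P_t(x,\cdot)$, with
a constant independent of $x\in H$ and $t\ge t_0$.
\end{theorem}

\begin{proof}
Let $X=X^0$ on $[0,1]$ and let $\nu$ be the law of $X_1$. By Theorem
\ref{thm:kernel}, the measures in the statement have densities with respect to
$\nu$ which are uniformly bounded above and away from zero. Such perturbations
preserve logarithmic Sobolev inequalities (the Holley--Stroock principle
\cite[Proposition 5.1.6]{BGL}). So it suffices to treat $\nu$.

\smallskip
\emph{Step 1: martingale representation.} Let $J$ be associated with $b=X$, and
put $S=1+\sup_{1/2\le t\le1}\|X_t\|_\infty$. Proposition \ref{prop:apriori} with
$q=\infty$ and $u=0$ gives $S\le C(1+N)$. By Lemma \ref{lem:J}(iii),
\begin{equation}\label{eq:JG}
\|J_{s,1}G\|_{H\to H}\le C\big(S^{1/2}+(1-s)^{-1/4}\big),\qquad0\le s<1.
\end{equation}
Let $f\in C_b^1(H)$. The random variable $f(X_1)$ is continuously differentiable
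along Cameron--Martin directions, with gradient $s\mapsto(J_{s,1}G)^*Df(X_1)$.
This gradient is square integrable by \eqref{eq:JG}. Hence $f(X_1)$ belongs to
the Malliavin--Sobolev space $\mathbb D^{1,2}$ (see \cite[Chapter 5]{Bog}), and
the Clark--Ocone formula reads
\begin{equation}\label{eq:CO}
M_t:=P_{1-t}f(X_t)=\nu(f)+
\int_0^t\big\langle\E_s\big[(J_{s,1}G)^*Df(X_1)\big],\mathrm dW_s\big\rangle.
\end{equation}

Assume now that $\inf f>0$ and $\nu(f)=1$. Define
\[
\Q=f(X_1)\,\P,\qquad p=D\log f(X_1),\qquad
I=\E^\Q\|p\|^2=\int_H\frac{\|Df\|^2}f\dd\nu.
\]
By Bayes' rule, \eqref{eq:CO} becomes
$\mathrm dM_s=M_s\langle u_s,\mathrm dW_s\rangle$, where
\[
u_s=\E_s^\Q\big[(J_{s,1}G)^*p\big].
\]
By Girsanov's theorem, $\tilde W=W-\int_0^\cdot u_s\dd s$ is a cylindrical Wiener
process under $\Q$. Define $\tilde z$ and $\tilde N$ from $\tilde W$ as $z$ and
$N$ were defined from $W$. Then $X=\Psi(0,\tilde z+z_u)$.

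\smallskip
\emph{Step 2: the size of the drift.} Set
\[
R=1+\Big(\sup_s\E_s^\Q\big[S^{1/2}\|p\|\big]\Big)^{1/2}
+\Big(\sup_s\E_s^\Q\|p\|\Big)^{2/3}.
\]
We claim that
\begin{equation}\label{eq:R}
\E^\Q R^3\le C(1+I).
\end{equation}
By \eqref{eq:JG}, a.s.\ and for a.e.\ $s$,
\begin{equation}\label{eq:u}
\|u_s\|\le C\big(R^2+R^{3/2}(1-s)^{-1/4}\big).
\end{equation}
Split $u=u'+u''$ path by path, where $u'=u1_{[0,1-R^{-2}]}$. Then
$\|u'_s\|\le CR^2$ and $\|u''_s\|\le CR^{3/2}(1-s)^{-1/4}$. Since $u''$ is
supported in an interval of length $R^{-2}$, \eqref{eq:G} gives
\[
\sup_{t\le1}\|z_{u''}(t)\|_{C^\eps}\le CR^{3/2}\int_0^{R^{-2}}r^{-3/4}\dd r\le CR.
\]
Apply Proposition \ref{prop:apriori} with $q=\infty$, with
$\zeta=\tilde z+z_{u''}$ and with the forcing $u'$. It is a deterministic
statement, so $u'$ need not be adapted. We obtain
\begin{equation}\label{eq:SR}
S\le C(\tilde N+R).
\end{equation}
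On the other hand, Doob's inequalities in $L^{3/2}(\Q)$ and $L^2(\Q)$ and
H\"older's inequality give
\[
\E^\Q R^3\le C\Big(1+\E^\Q\big[S^{3/4}\|p\|^{3/2}\big]+I\Big)
\le C\Big(1+\big(\E^\Q S^3\big)^{1/4}I^{3/4}+I\Big).
\]
The right-hand side is finite because $f$ is bounded. By \eqref{eq:SR},
$\E^\Q S^3\le C\,\E^\Q R^3$. Young's inequality now proves \eqref{eq:R}.

\smallskip
\emph{Step 3: a defective inequality.} Let $s_k=1-2^{-k}$, $k\ge0$. The random
variable $M_{s_k}=P_{2^{-k}}f(X_{s_k})$ has $\P$-mean one, so
$\inf P_{2^{-k}}f\le1$. The Harnack inequality \eqref{eq:H1} therefore gives the
deterministic bound $\log M_{s_k}\le C8^k$. Moreover,
\[
\log f(X_1)=\log M_{s_k}+\int_{s_k}^1\|u_s\|^2\dd s+\log\mathcal E_k,
\]
where
\[
\mathcal E_k=\exp\Big(\int_{s_k}^1\langle u_s,\mathrm d\tilde W_s\rangle
-\frac12\int_{s_k}^1\|u_s\|^2\dd s\Big),\qquad\E^\Q\mathcal E_k\le1.
\]
Let $\Sigma=\sum_k2^{-k}\mathcal E_k$. Then $\E^\Q\Sigma\le2$ and
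$\log\mathcal E_k\le k+\Sigma$. Using \eqref{eq:u}, we get, a.s.\ and for all $k$
simultaneously,
\[
\log f(X_1)\le C\big(8^k+2^{-k}R^4+R^3\big)+\Sigma.
\]
Choose the random index $k$ with $2^k\le R<2^{k+1}$. Then
$\log f(X_1)\le CR^3+\Sigma$, and \eqref{eq:R} yields
$\Ent_\nu f=\E^\Q\log f(X_1)\le C(1+I)$. We apply this to
$f=(g^2+\delta)/\nu(g^2+\delta)$ and let $\delta\to0$. The result is
\begin{equation}\label{eq:def}
\Ent_\nu(g^2)\le C\,\nu(\|Dg\|^2)+C\,\nu(g^2),\qquad g\in C_b^1(H).
\end{equation}

\smallskip
\emph{Step 4: removing the last term.} Let $\nu(g)=0$, $\nu(g^2)=1$ and
$\mathcal D=\nu(\|Dg\|^2)$. Apply \eqref{eq:CO} to $g$. By \eqref{eq:JG} and the
inequalities of Davis, Doob and H\"older,
\[
\nu(|g|)\le C\,\E\sup_s\E_s\big[S^{1/2}\|Dg(X_1)\|\big]
\le C\big(\E S^3\big)^{1/6}\mathcal D^{1/2}\le C\mathcal D^{1/2}.
\]
Jensen's inequality for the measure $g^2\nu$ gives
$\Ent_\nu(g^2)\ge-2\log\nu(|g|)$. With \eqref{eq:def} we obtain
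$-\log(C\mathcal D)\le C(1+\mathcal D)$, which forces $\mathcal D\ge c$. This is
the Poincar\'e inequality $\Var_\nu g\le C\nu(\|Dg\|^2)$.

Finally, Rothaus' lemma \cite[Lemma 5.1.4]{BGL} states that
\[
\Ent_\nu(g^2)\le\Ent_\nu\big((g-\nu(g))^2\big)+2\Var_\nu g.
\]
Together with \eqref{eq:def} and the Poincar\'e inequality, this proves the
logarithmic Sobolev inequality for $\nu$.
\end{proof}

\subsection{Related results}

\begin{corollary}
For every $1$-Lipschitz function $F:H\to\R$ and every $r>0$,
\[
\mu\big(F\ge\mu(F)+r\big)\le e^{-r^2/C_{LS}}.
\]
\end{corollary}

\begin{proof}
For $F\in C_b^1(H)$, Herbst's argument \cite[Section 5.4]{BGL} turns
\eqref{eq:LSI} into $\mu(e^{\lambda(F-\mu(F))})\le e^{C_{LS}\lambda^2/4}$. The
general case follows by truncation, finite dimensional projection and
mollification.
\end{proof}

\begin{remark}
Take $u=0$ in Lemma \ref{lem:coupling} and insert $v$ in \eqref{eq:BD}. This gives
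the log-Harnack inequality
\[
P_t\psi(x)\le\log P_te^\psi(y)+Ct^{-2}\|x-y\|_1^2,\qquad0<t\le1,
\]
for bounded Borel $\psi$, with a constant independent of $x$ and $y$.
\end{remark}

\begin{remark}
By \eqref{eq:BD}, $U(t,\cdot)=\psi_t$ is the value function associated with the
Hamilton--Jacobi--Bellman equation $\partial_tU=\mathcal LU+\frac12\|GDU\|^2$,
$U(0,\cdot)=\psi$, where $\mathcal L$ is the Kolmogorov operator of \eqref{eq:B}.
Theorem \ref{thm:H} bounds the oscillation and the global Lipschitz constant of
$U(t,\cdot)$ independently of the datum $\psi$.
\end{remark}

\section{The singular regime and the open KPZ equation}\label{sec:sing}

\subsection{Cole--Hopf solutions}

Let now $\gamma\in[1/4,1/2]$, let $\sigma>0$, and let $V$ be a finite signed
measure on $[0,1]$. From here on, constants may depend on $\gamma$, $\sigma$ and
$V$. Let $L=A_N+V$ be defined by the form
$\int(\partial f)^2\dd\xi-\int f^2\dd V$ on $H^1(0,1)$. Given independent Brownian
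motions $(\beta_k)_{k\ge0}$, consider the It\^o equation, in mild form,
\begin{equation}\label{eq:SHE}
\mathrm dZ=LZ\dd t+Z\dd\cW,\qquad\cW=\sum_{k\ge0}q_k\beta_kc_k,
\end{equation}
where $q_0=\sigma$ and $q_k=\sigma(k\pi)^{2\gamma-1}$ for $k\ge1$. On the state
space $E=\{h\in C([0,1]):h(0)=0\}$ we define the Markov process
\[
h_t=\log Z_t-\log Z_t(0),\qquad Z_0=e^h,
\]
and we write again $P_t\varphi(h)=\E\varphi(h_t)$.

The Cole--Hopf solution of \eqref{eq:B}, with $W=-\sum_{k\ge1}\beta_ke_k$, is
$X_t=2\partial h_t$ for $\sigma=1/2$ and
$V=\frac12\sum_{k\ge1}q_k^2\cos(2k\pi\xi)$. This $V$ is the nonconstant part of
the It\^o correction, and it is a finite measure. For $\gamma=1/2$ the noise $\cW$
is white, and $V=a\delta_0+b\delta_1$ gives the open KPZ equation with arbitrary
boundary parameters \cite{CSh,Parekh}.

Let $\cZ_t(\xi,\eta)$ be the solution of \eqref{eq:SHE} started from
$\delta_\eta$, so that $Z_t(\xi)=\int\cZ_t(\xi,\eta)Z_0(\eta)\dd\eta$. A kernel
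$K$ is called $TP_2$ if
\[
K(\xi,\eta)K(\xi',\eta')\ge K(\xi,\eta')K(\xi',\eta)
\qquad\text{whenever }\xi\le\xi',\ \eta\le\eta'.
\]
The next proposition is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:Z}
There are $\delta_0\in(0,1/2]$ and $C_0>0$ such that, for $\delta\in(0,\delta_0]$,
the kernel $\cZ_\delta$ is a.s.\ continuous, strictly positive and $TP_2$ on
$[0,1]^2$, and
\begin{equation}\label{eq:tail}
\P\big(|\log\cZ_\delta(\xi,\eta)|>C_0/\delta\big)\le\tfrac14e^{-1/\delta^2},
\qquad\xi,\eta\in[0,1].
\end{equation}
\end{proposition}

For continuous $h,h'$, let $d(h,h')\in[0,\infty]$ be the total variation of
$h-h'$. This is the $L^1$ distance of the corresponding velocities, up to a
factor $2$. The following lemma is a variant of Birkhoff's contraction property
of positive kernels, which was used for the KPZ equation in \cite{Rosati}.

\begin{lemma}\label{lem:TP}
Let $K$ be continuous, strictly positive and $TP_2$ on $[0,1]^2$, and put
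$\cT h=\log\int K(\cdot,\eta)e^{h(\eta)}\dd\eta$. Then
\[
d(\cT h,\cT h')\le\min\big\{d(h,h'),\,D(K)\big\},\qquad
D(K)=\log\frac{K(0,0)K(1,1)}{K(0,1)K(1,0)}.
\]
\end{lemma}

\begin{proof}
Let $\xi\le\xi'$. The function $r(\eta)=K(\xi',\eta)/K(\xi,\eta)$ is
nondecreasing, and $\exp(\cT h(\xi')-\cT h(\xi))$ is its mean under the
probability measure proportional to $K(\xi,\eta)e^{h(\eta)}\dd\eta$. This mean
lies in $[r(0),r(1)]$. So the increment of $\cT h'-\cT h$ over $[\xi,\xi']$ is at
most $\log(r(1)/r(0))$ in absolute value. The latter is the increment of
$\log(K(\cdot,1)/K(\cdot,0))$. Summing over a partition gives the bound $D(K)$.

If $h'-h$ is monotone, Chebyshev's association inequality compares the two means
of $r$ and shows that $\cT h'-\cT h$ is monotone. Its values lie between the
minimum and the maximum of $h'-h$. Hence $d(\cT h,\cT h')\le d(h,h')$ in this
case. The general case follows from the Jordan decomposition of $h'-h$ and the
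triangle inequality.
\end{proof}

\subsection{The Harnack inequality for $\gamma>1/4$}

\begin{theorem}\label{thm:sing}
Let $\gamma\in(1/4,1/2]$. There is $C>0$ such that, for all $t\in(0,1]$, all
$h,h'\in E$ and all Borel $\varphi:E\to[0,\infty]$,
\[
P_t\varphi(h')\le\exp\big(Ct^{-5}\big)\,P_t\varphi(h).
\]
Consequently there is a unique invariant measure, and Theorem \ref{thm:kernel}
holds on $E$ with $t^5$ in place of $t^3$.
\end{theorem}

\begin{proof}
Let $\tau\le\delta_0$, and assume first that $1\le\varphi\le e^{\cO}$ with
$\cO>0$.

\smallskip
\emph{Step 1: a Lipschitz estimate.} We prove the following analogue of
Hamilton's gradient estimate \cite{Ham}:
\begin{equation}\label{eq:Ham}
P_\tau\varphi(h')\le\exp\big(C\sqrt{\cO/\tau}\;d(h,h')\big)P_\tau\varphi(h).
\end{equation}
By subdividing the segment from $h$ to $h'$, we may assume $m:=d(h,h')\le1$. Let
$Z,Z'$ solve \eqref{eq:SHE} from $e^h,e^{h'}$, and set
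\[
Y_t=\Big(1-\frac t\tau\Big)Z'_t+\frac t\tau Z_t,\qquad
\phi_t=\frac{Z_t-Z'_t}{\tau Y_t}.
\]
By linearity, $\mathrm dY=LY\dd t+Y(\mathrm d\cW+\phi\dd t)$, with $Y_0=e^{h'}$
and $Y_\tau=Z_\tau$.

The function $g_t=\log(Z'_t/Z_t)$ satisfies $\|g_t\|_\infty\le m$, and its total
variation is at most $m$ by Lemma \ref{lem:TP}. Now $\tau\phi_t$ is a function of
$g_t$ which vanishes at $0$ and is Lipschitz on $[-1,1]$, uniformly in $t$. So
the supremum norm and the total variation of $\phi_t$ are at most $Cm/\tau$. It
follows that $|\langle\phi_t,c_k\rangle|\le Cm/(\tau(1+k))$. With
$v_k=\langle\phi,c_k\rangle/q_k$ we obtain
\[
\sum_{k\ge0}\int_0^\tau v_k^2\dd t\le\frac{Cm^2}\tau\sum_{k\ge0}(1+k)^{-4\gamma}
=:b^2.
\]
The series converges because $\gamma>1/4$.

Let $\mathcal E$ be the stochastic exponential of $-\sum_k\int v_k\dd\beta_k$ at
time $\tau$. By Girsanov's theorem, under $\mathcal E\,\P$ the process $Y$ is the
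solution of \eqref{eq:SHE} started from $e^{h'}$. Thus
$P_\tau\varphi(h')=\E[\mathcal E\varphi(h_\tau)]$. For $\alpha>0$ the norm of
$\mathcal E$ in $L^{1+1/\alpha}(\P)$ is at most $e^{b^2/(2\alpha)}$. By H\"older's
inequality and $1\le\varphi\le e^\cO$,
\[
P_\tau\varphi(h')\le e^{b^2/(2\alpha)}
\big(P_\tau(\varphi^{1+\alpha})(h)\big)^{1/(1+\alpha)}
\le e^{b^2/(2\alpha)+\alpha\cO}P_\tau\varphi(h).
\]
Optimizing in $\alpha$ gives \eqref{eq:Ham}.

\smallskip
\emph{Step 2: arbitrary initial conditions.} Let $h,h'\in E$ and drive both
solutions by the same noise. Put $n=\lceil(\cO\tau^2)^{1/3}\rceil$,
$\delta=\tau/n$ and $R=4C_0/\delta$. Up to additive constants, the evolution over
$[0,\tau]$ is the composition of $n$ maps $\cT$ whose kernels $K_1,\dots,K_n$ are
independent copies of $\cZ_\delta$. By Lemma \ref{lem:TP},
$d(h_\tau,h'_\tau)\le\min_iD(K_i)$. By \eqref{eq:tail} at the four corners of the
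square,
\[
\P\big(d(h_\tau,h'_\tau)>R\big)\le e^{-n/\delta^2}=e^{-n^3/\tau^2}\le e^{-\cO}.
\]
The Markov property and \eqref{eq:Ham} now give
\[
P_{2\tau}\varphi(h')=\E P_\tau\varphi(h'_\tau)
\le e^{CR\sqrt{\cO/\tau}}P_{2\tau}\varphi(h)+1
\le2e^{CR\sqrt{\cO/\tau}}P_{2\tau}\varphi(h).
\]
Since $R\le C(\tau^{-1}+(\cO/\tau)^{1/3})$, we conclude that
\[
\osc\log P_{2\tau}\varphi\le\log2+C\cO^{1/2}\tau^{-3/2}+C(\cO/\tau)^{5/6}
\le\tfrac1{64}\cO+C\tau^{-5}.
\]

\smallskip
\emph{Step 3: iteration.} For bounded Borel $\psi$ and $\psi_t=\log P_te^\psi$,
Step 2 gives $\osc\psi_t\le\frac1{64}\osc\psi_{t/2}+Ct^{-5}$ when $t\le4\delta_0$.
As $2^5<64$, iterating as in Theorem \ref{thm:H} yields $\osc\psi_t\le Ct^{-5}$.
This extends to $t\le1$ because $\osc\psi_t$ is nonincreasing, and to all
$\varphi\ge0$ by approximation. The proof of Theorem \ref{thm:kernel} then applies
without change.
\end{proof}

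\begin{remark}
The stationary measures of the open KPZ equation were constructed in \cite{CK}.
On a line of boundary parameters they are Brownian motions with drift. For these
parameters Theorem \ref{thm:sing} says that, for every $t>0$, the law of $h_t$ has
a density with respect to that Brownian law which is bounded above and away from
zero, uniformly in the initial profile.
\end{remark}

The same tools give a counterpart of \eqref{eq:DJP} at a fixed time, in a norm
that makes sense for distributions. Here $\gamma=1/4$ is allowed.

\begin{corollary}
Let $\gamma\in[1/4,1/2]$ and $X_t=2\partial h_t$. There is $\lambda>0$ such that
$\sup_{h\in E}\E\exp(\lambda\|X_t\|_{H^{-1}}^2)<\infty$ for every $t>0$.
\end{corollary}

\begin{proof}
Let $\delta\le t\wedge\delta_0$ and let $K$ be the kernel of the evolution over
$[t-\delta,t]$. By the proof of Lemma \ref{lem:TP}, $h_t(\xi)$ lies between the
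values of $\log(K(\xi,\eta)/K(0,\eta))$ at $\eta=0$ and $\eta=1$. By
\eqref{eq:tail}, $\P(|h_t(\xi)|>2C_0/\delta)\le e^{-1/\delta^2}$. Hence
$\E\exp(h_t(\xi)^2/(8C_0^2))$ is bounded uniformly in $\xi$ and $h$. We conclude
by Jensen's inequality in $\xi$, since $\|X_t\|_{H^{-1}}\le2\|h_t\|$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:Z}}\label{app}

The arguments are of a standard type; see \cite{CSh,Parekh} for white noise and
Robin conditions. We only use that $\sup_kq_k<\infty$. Convexity was used for
lower tails of the heat equation in \cite{MF}, and our use of Ehrhard's inequality
follows \cite{PV}.

\smallskip
\emph{Step 1: the deterministic kernel.} Let $p_t$ be the kernel of $e^{tL}$ and
$g_t(\xi)=(4\pi t)^{-1/2}e^{-\xi^2/(4t)}$. Then
\begin{equation}\label{eq:p}
c\,g_t(\xi-\eta)\le p_t(\xi,\eta)\le C\,g_t(\xi-\eta),\qquad
0<t\le1,\quad\xi,\eta\in[0,1].
\end{equation}
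For $V=0$ this follows from the method of images. In general we use
\[
g_{t-s}(\xi-\xi')\,g_s(\xi'-\eta)\le
\Big(\frac t{4\pi s(t-s)}\Big)^{1/2}g_t(\xi-\eta).
\]
It shows that the $j$-th term of the Duhamel series in $V$ is at most
$(C\sqrt t)^j$ times the Neumann kernel. This proves \eqref{eq:p} for small $t$,
and the semigroup property gives the rest. For smooth $V$ the kernel $p_t$ is
$TP_2$ by the Karlin--McGregor theorem \cite{KM}. This passes to measures $V$ by
weak approximation in the Duhamel series.

\smallskip
\emph{Step 2: the upper tail.} Fix $\xi,\eta$ and $\delta\le1/2$, and put
$\rho=\cZ_\delta(\xi,\eta)/p_\delta(\xi,\eta)$. Iterating the mild equation gives
the chaos expansion $\rho=1+\sum_{j\ge1}I_j$. By \eqref{eq:p} and the identity
$g_s^2=(8\pi s)^{-1/2}g_{s/2}$,
\[
\E I_j^2\le C^j\delta^{1/2}\int_{0=s_0<s_1<\dots<s_{j+1}=\delta}
\prod_{i=0}^j(s_{i+1}-s_i)^{-1/2}\dd s_1\cdots\mathrm ds_j
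\le\frac{(C\sqrt\delta)^j}{\sqrt{j!}}.
\]
Summing, and using hypercontractivity in each chaos, we get
\begin{equation}\label{eq:mom}
\E(\rho-1)^2\le C\sqrt\delta,\qquad
\big(\E|\rho|^n\big)^{1/n}\le Ce^{Cn^2\delta},\quad n\ge2.
\end{equation}
Markov's inequality with $n=1/\delta$ gives
$\P(\rho>e^{C/\delta})\le\frac18e^{-1/\delta^2}$ for $C$ large.

\smallskip
\emph{Step 3: approximation.} Let $B$ be the bridge from $\eta$ to $\xi$ in time
$\delta$ associated with $p$. It has continuous paths by \eqref{eq:p}. Comparing
chaos expansions, the conditional expectation of $\rho$ given
$\beta_0,\dots,\beta_n$ is
\[
\mathbf E_B\exp\Big(\sum_{k\le n}\int_0^\delta q_kc_k(B_s)\dd\beta_k(s)
-\frac12\sum_{k\le n}\int_0^\delta q_k^2c_k(B_s)^2\dd s\Big).
\]
Let $\tilde\rho$ be obtained by freezing $B_s$ at the left endpoints of a
partition of $[0,\delta]$. Then $\E\tilde\rho=1$, and $\tilde\rho\to\rho$ in
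$L^2(\P)$ as first the mesh tends to $0$ and then $n\to\infty$.

The kernel $p_\delta\tilde\rho$ is a composition of kernels $p_s$ and of
multiplications by positive functions. It is therefore $TP_2$, and the $TP_2$
inequality for $\cZ_\delta$ holds a.s.\ at any given points. Moreover, by
H\"older's inequality, $\log\tilde\rho$ is a convex function of finitely many
independent Gaussian variables.

\smallskip
\emph{Step 4: the lower tail.} Let $\Phi$ be the standard normal distribution
function. Ehrhard's inequality \cite{Ehr} implies that
$r\mapsto\Phi^{-1}(\P(F\le r))$ is concave whenever $F$ is a convex function of a
Gaussian vector. Denote this function by $\theta$ for $F=\log\tilde\rho$.

By \eqref{eq:mom}, if $\delta\le\delta_0$ with $\delta_0$ small and the
approximation is fine enough, then $\P(\tilde\rho\le1/2)\le1/4$. Also
$\P(\tilde\rho\le2)\ge1/2$. Thus $\theta(-\log2)\le\Phi^{-1}(1/4)<0$ and
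$\theta(\log2)\ge0$. By concavity $\theta(-r)\le-cr$ for $r\ge1$, with an absolute
constant $c$. In the limit,
\begin{equation}\label{eq:lower}
\P(\rho<e^{-r})\le e^{-c^2r^2/2},\qquad r\ge1.
\end{equation}
Since $|\log p_\delta|\le C/\delta$, Step 2 and \eqref{eq:lower} prove
\eqref{eq:tail}.

\smallskip
\emph{Step 5: continuity and positivity.} The form domain of $L$ is $H^1(0,1)$,
and $H^{3/4}\subset C^{1/4}$. Hence
$\|p_s(\xi,\cdot)-p_s(\xi',\cdot)\|\le Cs^{-3/8}|\xi-\xi'|^{1/4}$ for $s\le1$. The
Burkholder inequality in the mild equation, together with \eqref{eq:p} and
\eqref{eq:mom}, then gives
\[
\big(\E|\cZ_\delta(\xi,\eta)-\cZ_\delta(\xi',\eta)|^n\big)^{1/n}
\le C_{n,\delta}|\xi-\xi'|^{1/4}.
\]
The same holds in $\eta$, because time reversal shows that $\cZ_\delta$ and its
transpose have the same law. By the Kolmogorov test $\cZ_\delta$ has a
$\frac18$-H\"older version. By Step 3 this version is a.s.\ nonnegative and
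$TP_2$. If it vanished somewhere, the integral of $\cZ_\delta^{-16}$ over
$[0,1]^2$ would be infinite. By \eqref{eq:lower} this integral has finite mean, so
$\cZ_\delta$ is a.s.\ strictly positive. \qed

\end{document}
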